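# A dichotomy for the Kaplan–Yorke formula in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu$ be an ergodic hyperbolic measure of a $C^\infty$ diffeomorphism of a closed three-manifold. We prove that the dimension of $\mu$ equals its Lyapunov (Kaplan–Yorke) dimension, unless the two extreme Lyapunov foliations are jointly integrable to infinite order along $\mu$. In that case the plane field they span agrees almost everywhere with a smooth one along typical leaves. We assume no genericity, no uniform hyperbolicity, no domination and no product structure. The underlying theorem holds for $C^2$ diffeomorphisms in any dimension. As an application, the Kaplan–Yorke formula holds for every $C^2$ diffeomorphism that is $C^1$-close to a hyperbolic automorphism of $\mathbb T^3$.

## 1. Introduction

For an integer $b\ge2$ and $1/b<\lambda<1$, the graph of $W(x)=\sum_{n\ge0}\lambda^n\cos(2\pi b^nx)$ has Hausdorff dimension
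$$D=2+\frac{\log\lambda}{\log b}.$$
For $\lambda$ near $1$ this is due to Barański, Bárány and Romanowska [3], and Keller [16] gave an elementary proof. Shen [25] obtained it for all $\lambda$. Ren and Shen [24] found that it is one side of a dichotomy: if the cosine is replaced by any analytic periodic function, then either the formula holds or $W$ is analytic. Recent extensions cover finite smoothness [20] and real bases [21].

Behind these results is a three-dimensional hyperbolic system with exponents $\log b>0>\log\lambda>-\log b$. The number $1+D$ is the Lyapunov dimension of its natural measure, so the formula is an instance of the Kaplan–Yorke formula [9, 14]. The latter holds for SRB measures on surfaces [28] and for sufficiently random diffeomorphisms [19]. From dimension three on it can fail, and it was therefore conjectured only for typical systems; see [11]. A statement about typical systems says nothing about a given one. We ask what a given diffeomorphism must look like if the formula fails.

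Two lines of work are closest to this question. Li, Pan, Tong and Xu [20, Theorem C], extending the self-affine theory of [4], proved the dimension formula for Bernoulli measures on surface horseshoe repellers with a dominated splitting and a non-integrability property. Katz [15], Alvarez, Leguil, Martinchich and Santiago [1], Eskin, Potrie and Zhang [8], and Brown, Eskin, Filip and Rodriguez Hertz [7] study measures that are absolutely continuous along a strong foliation. They show that non-integrability forces absolute continuity in further directions.

Here we prove a dichotomy for all ergodic hyperbolic measures. Only positive entropy along the strong foliation is needed, and the holonomies may be merely Hölder continuous on Pesin sets.

As in [16], the unstable coordinate supplies a family of projections along strong stable leaves. We compare two of them by means of Hochman's inverse theorem [12]. The idea of obtaining a sumset from two projections of equal dimension is due to Wu [27], and it was brought to nonlinear dynamics in [20]. We estimate the joint entropy of the two projections by a telescoping sum. This requires no angle between them, and no knowledge of the scale at which they separate. Section 3.5 adapts the templates of Tsujii and Zhang [26] and of [8].

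## 2. The main results

Throughout, $f$ is a $C^2$ diffeomorphism of a closed manifold $M\subset\mathbb R^d$, and $\mu$ is an ergodic invariant probability measure with entropy $h$ and without zero exponents. For positive numbers $\chi_1,\dots,\chi_k$ let
$$\delta(h;\chi_1,\dots,\chi_k)=\max\Big\{\sum t_i:\ 0\le t_i\le1,\ \sum t_i\chi_i\le h\Big\}.$$
The *Lyapunov dimension* $D_L(\mu)$ is the sum of two such terms, one for the positive exponents and one for the moduli of the negative exponents, both listed with multiplicity. For an SRB measure it is the Kaplan–Yorke dimension. By [18] and [6], $\mu$ is exact dimensional and
$$\dim\mu=\delta^u+\delta^s\le D_L(\mu),$$
where $\delta^u,\delta^s$ are the dimensions of the conditional measures $\mu^u_x,\mu^s_x$ on unstable and stable manifolds.

Suppose that the largest negative exponent $-\chi$ is simple and is not the only negative one. The others define a bundle $E^{ss}$ and strong stable manifolds $W^{ss}$, of codimension one in $W^s$. Let $\mu_x^{ss}$, $\delta^{ss}$ and $h^{ss}$ be the conditional measures, dimension and entropy along $W^{ss}$. By [18],
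$$\gamma:=\delta^s-\delta^{ss}\in[0,1],\qquad h=h^{ss}+\gamma\chi,\qquad \delta^{ss}>0\iff h^{ss}>0. \tag{2.1}$$

A *block* is a compact subset $\Lambda$ of a Pesin set that has positive measure and whose diameter is sufficiently small compared with the common size of its local invariant manifolds. For $x',y\in\Lambda$ put
$$[x',y]=W^s_{\rm loc}(x')\cap W^u_{\rm loc}(y),\qquad \Delta(x',y)=\operatorname{dist}\big([x',y],W^{ss}_{\rm loc}(x')\big).$$
If $x'\in W^u_{\rm loc}(x)$ and $y\in W^{ss}_{\rm loc}(x)$, then $\Delta(x',y)$ measures the failure of a quadrilateral of unstable and strong stable leaves to close up.

We call $\mu$ *jointly integrable to infinite order* if the following holds for every block $\Lambda$ and all $q,\kappa\in\mathbb N$. For $\mu$-a.e. $x\in\Lambda$ and $(\mu_x^u)^q$-a.e. $x^1,\dots,x^q\in\Lambda\cap W^u_{\rm loc}(x)$,
$$\liminf_{r\to0}\frac{\log\mu^{ss}_x\{y\in\Lambda\cap W^{ss}_{\rm loc}(x):\ |y-x|\le r,\ \max_i\Delta(x^i,y)\le r^\kappa\}}{\log r}=\delta^{ss}. \tag{2.2}$$
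Thus it costs no dimension to require that $q$ quadrilaterals close up to order $\kappa$.

**Theorem 2.1.** *Let $M$ have any dimension, and let the largest negative exponent of $\mu$ be simple. If $\delta^{ss}>0$ and $\gamma<1$, then $\mu$ is jointly integrable to infinite order.*

*Remark.* In the absence of this integrability, (2.1) gives $\gamma=\min\{1,h/\chi\}$. If in addition the $\mu_x^{ss}$ are absolutely continuous, then so are the $\mu_x^s$, by [18]. This is the type of conclusion obtained in [1, 8, 15].

**Theorem 2.2.** *Let $\dim M=3$, let $f$ be $C^\infty$, and suppose that $\dim\mu\ne D_L(\mu)$. Then, after replacing $f$ by $f^{-1}$ if necessary:*

1. *The exponents are $\chi_u>0>-\chi>-\chi_s$, and $\mu$ is jointly integrable to infinite order.*
2. *For $\mu$-a.e. $x$, the plane field $E^u\oplus E^{ss}$ agrees $\mu^u_x$-a.e. with a $C^\infty$ plane field along $W^u(x)$.*

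*If moreover $\mu$ is the SRB measure of a transitive hyperbolic attractor with a dominated splitting into three lines, then $E^u\oplus E^{ss}$ is $C^\infty$ along every unstable leaf of the attractor.*

*Remark.* The slope of $E^u\oplus E^{ss}$ along an unstable leaf satisfies a functional equation of Weierstrass type, see (3.14). For the attractors in the last assertion, one leaf on which this function is not smooth suffices for the Kaplan–Yorke formula.

The formula does fail for the product of a hyperbolic automorphism of $\mathbb T^2$ with a weak sink on the circle. On the other hand, (1) and (2) are not sufficient for failure, as the automorphisms of $\mathbb T^3$ show. Near these there are no exceptions at all.

**Theorem 2.3.** *Every hyperbolic automorphism of $\mathbb T^3$ has a $C^1$-neighbourhood in which $\dim\mu=D_L(\mu)$ for every $C^2$ diffeomorphism and every equilibrium state $\mu$ of a Hölder potential. In particular this holds for the SRB measure.*

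## 3. Proofs

Section 3.1 states an entropy inequality, whose proof is postponed to Section 3.7. Sections 3.2 and 3.3 introduce a coordinate transverse to $W^{ss}$. The three theorems are proved in Sections 3.4–3.6. The value of a constant $C$ may change from line to line.

### 3.1. An entropy inequality

Entropies of random variables are measured in bits. We write $[Z]_k=\lfloor2^kZ\rfloor$, coordinatewise for vectors. For a discrete variable $V$, let $\mathbf i(V\mid\mathcal G)$ be its conditional information function, and let $\mathbf H(V\mid\mathcal G)$ be the entropy of its conditional law. Both have mean $H(V\mid\mathcal G)$. Mutual information is denoted by $I$. Put
$$\Gamma(V,\tau\mid\mathcal G)=\mathbb E\big(\tau-\mathbf i(V\mid\mathcal G)\big)_+ .$$
Since $p\mapsto p(\tau+\log_2p)_+$ is convex, $\Gamma$ increases with $\mathcal G$. Moreover,
$$
\begin{aligned}
\mathbb E(\tau-\mathbf H(V\mid\mathcal G))_+&\le\Gamma(V,\tau\mid\mathcal G),\\
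\Gamma(V,\tau\mid\mathcal G)&\le\Gamma(V',\tau\mid\mathcal G)+H(V'\mid V,\mathcal G),\\
\Gamma(V,\tau\mid\mathcal G,V')&\le\Gamma(V,\tau\mid\mathcal G)+I(V;V'\mid\mathcal G)+1.
\end{aligned}\tag{3.1}
$$
These follow from Jensen's inequality, the chain rule, and the fact that the negative part of $\mathbf i(V\mid\mathcal G)-\mathbf i(V\mid\mathcal G,V')$ has mean at most $1$. If $P=P_0(\,\cdot\mid\Omega)$, conditioning on $1_\Omega$ gives
$$I_P\le (I_{P_0}+1)/P_0(\Omega),\qquad \Gamma_P\le(\Gamma_{P_0}+2)/P_0(\Omega). \tag{3.2}$$

**Proposition 3.1.** *Let $0\le\gamma<1$, $\beta>0$ and $m\in\mathbb N$. There is $C_0=C_0(\gamma,\beta,m)$ with the following property. Let $X,Y$ be bounded real random variables, let $j<j'=j+L$ be integers, and let $[X]_j,[Y]_j$ be $\mathcal G$-measurable. For $l\in\mathbb N$ put*
$$R_l=\frac1l\sum_{k=j}^{j'-1}\Gamma\big([X]_{k+l},\gamma l\ \big|\ [X]_k,[Y]_{j'},\mathcal G\big),$$
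$$Q_l=H([X]_{j'}\mid\mathcal G)+H([X+Y]_{j'}\mid\mathcal G)-2\gamma L+2R_l+2l+1.$$
*Then, for every $l$,*
$$H([Y]_{j'}\mid\mathcal G)\le\beta L+\frac{4R_m}{1-\gamma}+C_0(Q_l+1).$$

Roughly speaking, suppose that $X$ and $X+Y$ have at most $\gamma$ bits per scale, and that $X$ keeps $\gamma$ bits at most scales when $Y$ is known. Then $Y$ has almost no entropy. The variables need not be independent.

### 3.2. The weak stable coordinate

We use Pesin theory as presented in [5]. Fix $\varepsilon>0$, small in terms of $f$ and $\mu$. On an invariant set of full measure there is a function $\ell\ge1$ with $\ell\circ f^{\pm1}\le e^\varepsilon\ell$, whose powers bound the constants of the theory. On the Pesin set $\{\ell\le\ell_0\}$, the bundles $E^u,E^s,E^{ss}$ are Hölder continuous. Their exponent is independent of $\varepsilon$ and $\ell_0$, and their constant is bounded by a power of $\ell_0$. The local manifolds and their holonomies are also Hölder continuous there.

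Let $\alpha_x$ be a linear functional on $\mathbb R^d$ that vanishes on $E^u(x)\oplus E^{ss}(x)\oplus(T_xM)^\perp$ and has norm one on $E^s(x)$. Then $\alpha_{f^nx}\circ Df^n=\lambda_n(x)\alpha_x$ on $T_xM$, where $\lambda_n$ is a scalar cocycle with exponent $-\chi$. For $y\in W^s(x)$ put
$$c_x(y)=\lim_{n\to\infty}\lambda_n(x)^{-1}\alpha_{f^nx}(f^ny-f^nx).$$
For $y\in W^s_{\rm loc}(x)$, Taylor's formula bounds the difference of consecutive terms by $C\ell(x)^Ce^{-n(\chi-C\varepsilon)}|y-x|^2$. Hence the limit exists, and
$$c_{fx}\circ f=\lambda_1(x)c_x,\qquad |c_x(y)-\alpha_x(y-x)|\le C\ell(x)^C|y-x|^2\quad\text{on }W^s_{\rm loc}(x). \tag{3.3}$$
The derivatives along the leaf converge in the same way, and $dc_x(y)$ differs from $\alpha_x$ on $T_yW^s$ by at most $C\ell(x)^C|y-x|$. Thus $c_x$ is a $C^1$ submersion whose level sets are the strong stable leaves.

If $z\in W^s(x)$ is regular, then $dc_x(z)=\omega\alpha_z$ on $E^s(z)$ for some $\omega\ne0$. Applying $f^n$ and linearizing at $f^nz$ gives $c_x-c_x(z)=\omega c_z$. So each stable leaf carries one coordinate $c$, up to affine changes.

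By [18, §11], the image under $c$ of the conditional measure on a bounded part of a typical stable leaf has lower pointwise dimension at least $\gamma$ almost everywhere. Consequently, if a random point $z$ in a typical local stable leaf has a law absolutely continuous with respect to $\mu_x^s$, then
$$H([c(z)]_N)=\gamma N+o(N). \tag{3.4}$$
The lower bound is Fatou's lemma. For the upper bound, $c$ is Lipschitz, so
$$H([c(z)]_N)\le H([z]_N)-H([z]_N\mid c(z))+O(1)=(\delta^s-\delta^{ss})N+o(N).$$

We need two normalizations of $c$.

#### 3.2.1. Normalization on a partition

Let $\xi$ be a measurable partition subordinate to $W^s$, with bounded atoms, such that $\xi_n:=f^n\xi$ increases [17]. On each atom of $\xi$, let $b$ be an affine function of $c$ with infimum $0$ and supremum $1$, chosen measurably. Put
$$p_n(z)=\operatorname{diam}b(\xi_n(z)).$$
Then $0<p_1\le1$ and $p_n=\prod_{j<n}p_1\circ f^{-j}$. The nonnegative function $-\log p_1$ is measurably cohomologous to $-\log|\lambda_1|\circ f^{-1}$. Its Birkhoff averages therefore tend to $\chi$ in probability. It follows that it is integrable, and that $p_n=e^{-n\chi+o(n)}$ almost everywhere.

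Let $n_k(z)$ be the first $n$ with $p_n(z)\le2^{-k}$. Let $\mathcal B_k$ be the partition with atoms $\xi_{n_k(z)}(z)$. These partitions increase with $k$, and $H([b]_k\mid\mathcal B_k)\le1$.

#### 3.2.2. Normalization on a block

Fix a block $\Lambda$ and write $\mu_\Lambda=\mu(\,\cdot\mid\Lambda)$. Let $s(x)$ and $u(x)$ be the points where $W^s_{\rm loc}(x)$ and $W^u_{\rm loc}(x)$ meet fixed transversal discs. They are bi-Hölder coordinates on $\{[x,y]:x,y\in\Lambda\}$.

Choose a second transversal to the stable leaves, meeting $W^s_{\rm loc}(x)$ in a point $\tilde s(x)$ with $c_x(\tilde s(x))\ne c_x(s(x))$ for all $x\in\Lambda$. On $W^s_{\rm loc}(x)$ let $a$ be the affine function of $c_x$ with $a(s(x))=0$ and $a(\tilde s(x))=1$.

The approximants of $c_x$ converge exponentially fast, and their Hölder constants in $(x,y)$ grow at most exponentially. Hence $a$ is a Hölder function of $(s,u)$.

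### 3.3. Three lemmas

The first lemma says that $b$ has at least $\gamma$ bits per scale, even on the atoms of $\mathcal B_k$.

**Lemma 3.2.** *With respect to $\mu$,*
$$r_m:=\limsup_{N\to\infty}\frac1{mN}\sum_{k=1}^N\Gamma([b]_{k+m},\gamma m\mid\mathcal B_k)\longrightarrow0\qquad(m\to\infty).$$

*Proof.* Let $\nu_z$ be the conditional law of $b$ on $\xi(z)$, and put
$$\psi_m(z)=\Big(\gamma+\frac1m\log_2\nu_z\big(B(b(z),2^{-m}/p_1(fz))\big)\Big)_+ .$$
Then $0\le\psi_m\le\gamma$, and $\psi_m\to0$ almost everywhere.

Let $n=n_k(z)$. On $\xi_n(z)$ we have $b=\pm p_n(z)\,b\circ f^{-n}+\text{const}$, and $p_n(z)>2^{-k}p_1(f^{1-n}z)$. Therefore
$$\big(\gamma m-\mathbf i([b]_{k+m}\mid\mathcal B_k)(z)\big)_+\le m\,\psi_m(f^{-n}z).$$
A given $n$ occurs for at most $1+|\log_2p_1(f^{1-n}z)|$ values of $k$, and $n_N/N\to(\log2)/\chi$. The ergodic theorem and the reverse Fatou lemma give
$$r_m\le C\int\psi_m\,(1+|\log_2p_1\circ f|)\,d\mu .$$
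This tends to zero by dominated convergence. ∎

The second lemma replaces differentiability of the unstable holonomy.

**Lemma 3.3.** *For a.e. $z\in\Lambda$ and every $z'\in\Lambda\cap W^u_{\rm loc}(z)$ there is a number $J(z,z')\ne0$, measurable in $(z,z')$, such that*
$$\sup_{y\in\Lambda\cap\xi_n(z)}\big|a([z',y])-a(z')-J(z,z')(b(y)-b(z))\big|=o(p_n(z)).$$

*Proof.* Write $z_{-k}=f^{-k}z$, and likewise for other points. Put $y'=[z',y]$. There are $\theta>0$, independent of $\varepsilon$, and signs $\sigma_k$ such that
$$|z_{-k}-z'_{-k}|+|y_{-k}-y'_{-k}|+\|\alpha_{z'_{-k}}-\sigma_k\alpha_{z_{-k}}\|\le Ce^{-\theta k}. \tag{3.5}$$
Let $J_k=\sigma_k\lambda_k(z'_{-k})/\lambda_k(z_{-k})$. Composing the two functionals in (3.5) with $Df$ shows that $J_{k+1}/J_k=1+O(e^{-(\theta-C\varepsilon)k})$. So $J_k$ converges at this rate to some $J_\infty\ne0$.

Fix $\eta>0$ with $\theta(1-\eta)\ge2\eta\chi$, and let $k=\lfloor(1-\eta)n\rfloor$. For a.e. $z$, in the metric of the leaf,
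$$\max_{0\le j\le k}\operatorname{diam}f^{-j}\xi_n(z)\le e^{-\eta\chi n+o(n)}. \tag{3.6}$$
Indeed, $f^{-j}\xi_n(z)\subset f^{n'-j}\xi(z_{-n'})$ for $n'\le n$. We can take for $n'=n-o(n)$ a return time to a set on which $\operatorname{diam}f^i\xi(\cdot)\le e^{-i\chi+o(i)}$ uniformly.

For bounded $j$, the distance $|y'_{-j}-z'_{-j}|$ tends to zero as $n\to\infty$. For the remaining $j\le k$, (3.5) and (3.6) make it much smaller than the size of the local manifolds at $z'_{-j}$. By induction on $j$, we get $y'_{-k}\in W^s_{\rm loc}(z'_{-k})$.

The vectors $y_{-k}-z_{-k}$ and $y'_{-k}-z'_{-k}$ have length at most $e^{-\eta\chi n+o(n)}$ and differ by $O(e^{-2\eta\chi n})$. Applying (3.3) at $z_{-k}$ and at $z'_{-k}$ gives
$$|c_{z'}(y')-J_\infty c_z(y)|\le|\lambda_k(z_{-k})|\,e^{-2\eta\chi n+C\varepsilon n+o(n)}\le e^{-(1+\eta)\chi n+C\varepsilon n+o(n)}.$$
This is $o(p_n(z))$ for small $\varepsilon$. Finally, $a-a(z')$ and $b-b(z)$ are nonzero multiples of $c_{z'}$ and $c_z$. ∎

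The third lemma replaces product structure, in the spirit of [6].

**Lemma 3.4.** *With respect to $\mu_\Lambda$, we have $I([s]_N;u)+I([u]_N;s)=o(N)$.*

*Proof.* Mañé's construction [22] gives a partition $\mathcal P$ of finite entropy with the following property. If $x,y\in\Lambda$ have the same $\mathcal P$-name at times $0,\dots,n$, or at times $-n,\dots,0$, then at these times the orbit of $y$ stays in the Pesin charts along the orbit of $x$. In the first case $|s(x)-s(y)|$ is exponentially small in $n$. In the second case $|u(x)-u(y)|$ is.

Thus, on $\Lambda$, the name at times $\le0$ determines $u$. The name at times $0,\dots,CN$ determines $[s]_N$ up to boundedly many choices. Under $\mu$, these two names have mutual information
$$H\Big(\bigvee_{i=0}^{CN}f^{-i}\mathcal P\Big)-CN\,h_\mu(f,\mathcal P)=o(N).$$
Now use (3.2). The other term is treated symmetrically. ∎

### 3.4. Telescoping: proof of Theorem 2.1

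Let $P_0$ be the law of $(x,x^1,\dots,x^q)$, where each point has law $\mu_\Lambda$, all have the same value of $u$, and they are conditionally independent given $u$.

Up to a null set, this space is a countable union of compact sets $\Omega$ of positive measure on which:

- $s(x)$ and $\xi(x)$ determine each other;
- the functions $J(x,x^i)$ are continuous;
- the limit in Lemma 3.3 and the limits $n_k\to\infty$ and $\operatorname{diam}\xi_n(x)\to0$ are uniform.

The first property can be arranged because, modulo null sets, an atom of either partition meets only countably many atoms of the other. The other two follow from the theorems of Lusin and Egorov. We fix such an $\Omega$ and work with $P=P_0(\,\cdot\mid\Omega)$.

#### 3.4.1. Comparing two projections

Fix $i$ and write $x'=x^i$, $a'=a(x')$ and $b=b(x)$. The partitions $\xi$ and $\mathcal B_k$ refer to $x$. Let $V=[s(x')]_{C_*N}$. Here the integer $C_*$ is so large that, for large $N$, the digits $[s]_{C_*N}$ and $[u]_{C_*N}$ determine $a$ to within $2^{-2N}$. We claim that
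$$H([a']_N\mid\xi,b,V)=o(N). \tag{3.7}$$

By conditional independence, Lemma 3.4 and (3.2), we have $I(V;x)=o(N)$. Since $V$ is a function of $s(x')$, we also have
$$I([a']_N;s(x')\mid V)\le I([u]_{C_*N};s(x'))+O(1)=o(N).$$
Together with (3.4) and dominated convergence, this gives
$$H([b]_N\mid\xi)\le\gamma N+o(N),\qquad H([a']_N\mid V)\le\gamma N+o(N). \tag{3.8}$$

Next,
$$I([b]_{k+m};V\mid\mathcal B_k)\le H(V\mid\mathcal B_k)-H(V\mid\mathcal B_{k+m})+1.$$
The sum of these terms over $k\le N$ is at most $mI(V;x)+N$. So (3.1), (3.2) and Lemma 3.2 yield, for every fixed $m$,
$$\sum_{k=1}^N\Gamma([b]_{k+m},\gamma m\mid\mathcal B_k,V)\le C(mr_m+1)N+o(N). \tag{3.9}$$

Fix a large integer $L$. Let $\hat J$ be $J(x,x')$ rounded to a multiple of $2^{-L}$. It is bounded away from $0$ and $\infty$, independently of $L$. Put
$$X=\hat Jb,\qquad Y=a'-\hat Jb,\qquad\text{so that } X+Y=a'.$$
There is $k_0=k_0(L)$ such that, for large $N$,
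$$H(\hat J,[X]_k,[Y]_{k+L}\mid\mathcal B_k,V)\le C\qquad(k_0\le k\le N), \tag{3.10}$$
with $C$ independent of $L$.

To see this, take two realizations $(x,x')$ and $(y,y')$ in $\Omega$ with the same $V$ and the same atom of $\mathcal B_k$. They are close, so their values of $J$ differ by at most $2^{-L}$. Also $|b(y)-b(x)|\le2^{-k}$ and $|a(y')-a([x',y])|\le2^{-2N}$. If their values of $\hat J$ agree, Lemma 3.3 shows that their values of $Y$ differ by at most $3\cdot2^{-k-L}$. This proves (3.10).

Apply Proposition 3.1 to each window $[j,j+L]\subset[k_0,N]$ with $j\in L\mathbb N$, using
$$\mathcal G_j=\sigma(\xi,V,\hat J,[X]_j,[Y]_j).$$
By monotonicity of $\Gamma$, (3.1) and (3.10), for $k$ in this window and every $l$,
$$\Gamma([X]_{k+l},\gamma l\mid[X]_k,[Y]_{j+L},\mathcal G_j)\le\Gamma([b]_{k+l},\gamma l\mid\mathcal B_k,V)+C.$$
By (3.9), the quantities $R_l$ of all the windows therefore sum to a number at most $C(r_l+1/l)N+o(N)$.

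The remaining terms telescope. By (3.8),
$$\sum_jH([X]_{j+L}\mid\mathcal G_j)\le H([X]_N\mid\xi,\hat J)\le\gamma N+o(N),$$
$$\sum_jH([a']_{j+L}\mid\mathcal G_j)\le H([a']_N\mid V)+N/L\le\gamma N+N/L+o(N).$$
The term $N/L$ accounts for the carries in $[X+Y]_j$. Since $\hat J$ takes finitely many values, the chain rule also gives
$$H([a']_N\mid\xi,b,V)\le\sum_jH([Y]_{j+L}\mid\mathcal G_j)+O_L(1).$$
Altogether,$$\limsup_{N\to\infty}\frac{H([a']_N\mid\xi,b,V)}N\le\beta+C\Big(r_m+\frac1m\Big)+C\,C_0(\gamma,\beta,m)\Big(r_l+\frac1l+\frac lL\Big).$$
Let $L\to\infty$, then $l\to\infty$, then $m\to\infty$, and finally $\beta\to0$. This proves (3.7).

#### 3.4.2. Closing the quadrilaterals

Let $Z$ be the list of the variables $V$ and $[a']_N$ for $i=1,\dots,q$. Under $P_0$ the $q$ variables $V$ are conditionally independent given $x$. So their joint mutual information with $x$ is still $o(N)$, also under $P$. With (3.7), this gives $I(Z;x\mid\xi,b)=o(N)$.

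Fix $0<\sigma<1/\kappa$, and put $U=[x]_{\lfloor\sigma N\rfloor}$ and $r=\sqrt d\,2^{-\lfloor\sigma N\rfloor}$. As $U$ is a function of $x$,
$$I(Z;x\mid\xi,b,U)=o(N). \tag{3.11}$$

Let $F_r$ be the set in the numerator of (2.2). For large $N$, the conditional law of $x$ given $(\xi,b,U,Z)$ is carried by $F_r$. Indeed, a point $y$ with the same data lies on $W^{ss}_{\rm loc}(x)$ within distance $r$ of $x$. It satisfies $|a([x^i,y])-a(x^i)|\le2^{1-N}$, and hence $\Delta(x^i,y)\le C2^{-N}\le r^\kappa$.

A probability measure carried by $F$ has relative entropy at least $-\log_2\nu(F)$ with respect to $\nu$. So (3.11) implies that
$$\frac1N\log P(x\in F_r\mid\xi,b,U)\to0\quad\text{in probability},$$
where $F_r$ is held fixed in taking the conditional probability.

The law of $x$ given $(\xi,b)$ has a bounded density with respect to $\mu_x^{ss}$ on each typical leaf. It gives the cube specified by $U$ the mass $r^{\delta^{ss}+o(1)}$. Hence, almost surely along a subsequence,
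$$\mu_x^{ss}(F_r)\ge r^{\delta^{ss}+o(1)}.$$
The opposite inequality holds because $F_r\subset B(x,r)$. This proves (2.2). ∎

### 3.5. Proof of Theorem 2.2

If $h=0$, then $\dim\mu=D_L(\mu)=0$. If there is only one distinct exponent of each sign, equality follows from [18, 6]. Otherwise we may assume that the exponents are $\chi_u>0>-\chi>-\chi_s$. Then
$$\delta^u=h/\chi_u,\qquad h=\gamma\chi+\delta^{ss}\chi_s .$$
So $\dim\mu\ne D_L(\mu)$ precisely when $\delta^{ss}>0$ and $\gamma<1$, and (1) follows from Theorem 2.1.

Take $\kappa=4$ in (2.2). The ball $B(x,r^2)$ has $\mu_x^{ss}$-measure $r^{2\delta^{ss}+o(1)}$, so along a sequence of radii it cannot contain $F_r$. Hence, for almost every tuple $(x,x^1,\dots,x^q)$, there are points
$$y\in\Lambda\cap W^{ss}_{\rm loc}(x)\setminus\{x\},\quad y\to x,\quad\text{with}\quad\max_i\Delta(x^i,y)\le|y-x|^2. \tag{3.12}$$
Up to this point we have used only that $f$ is $C^2$.

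#### 3.5.1. Normal forms

Let $\varphi_x:\mathbb R\to W^u(x)$ be the usual smooth linearizing parametrizations [13]. They satisfy $\varphi_x(0)=x$, $|\varphi_x'(0)|=1$ and $f\varphi_x(t)=\varphi_{fx}(\rho_xt)$. The following lemma is known [8, 26], and we recall its proof.

**Lemma 3.5.** *There are $d_0\in\mathbb N$ and $C^\infty$ frames of $TM/TW^u$ along the curves $\varphi_x$, measurable in $x$, in which $Df$ has the matrix*
$$B_x(t)=\begin{pmatrix}\omega_1(x)&g_x(t)\\0&\omega_2(x)\end{pmatrix}. \tag{3.13}$$
*Here $g_x$ is a polynomial of degree at most $d_0$, and $\omega_1,\omega_2$ have exponents $-\chi,-\chi_s$.*

*Proof.* Start with frames near $t=0$ that lie in the Oseledets lines at $t=0$ and whose derivatives grow subexponentially along orbits. Let $A_x(t)$ be the matrix of $Df$.

To remove its coefficient $e(x)$ of $t^l$ in the entry $(i,j)$, we must solve
$$\rho_x^l\,\omega_j(x)\,w(fx)=\omega_i(x)\,w(x)+e(x).$$
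Summation over the past gives a solution whenever $\omega_i/(\rho^l\omega_j)$ has negative exponent. For $l\ge1$, this covers all terms except finitely many in the entry $(1,2)$. So we can arrange that $A_x=B_x+O(t^k)$, with $B_x$ as in (3.13) and $k$ as large as we wish.

Let $A^{(m)},B^{(m)}$ be the products along the last $m$ steps of the backward orbit of $(x,t)$. The increments of $A^{(m)}(B^{(m)})^{-1}$, and all their derivatives, are $O(C^me^{-k\chi_um})$ near $t=0$, with $C$ independent of $k$. For large $k$ the limit conjugates $A$ to $B$. The conjugacy equation extends the resulting frames to all of $\mathbb R$. ∎

The first frame vector has backward exponent $\chi$, so it is transverse to $E^{ss}$ modulo $E^u$. Thus, at typical points $\varphi_x(t)$, the line $(E^u\oplus E^{ss})/E^u$ is spanned by a vector $(T_x(t),1)$, and
$$\omega_2(x)\,T_{fx}(\rho_xt)=\omega_1(x)\,T_x(t)+g_x(t). \tag{3.14}$$
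We show that $T_x$ agrees almost everywhere with a polynomial.

#### 3.5.2. Nearby unstable leaves

Use the frames to define tubular coordinates $(t,v)\in\mathbb R\times\mathbb R^2$ around compact pieces of unstable leaves. Fix a typical $x\in\Lambda$. Fix a compact interval $\mathcal I$ such that $\varphi_x(\mathcal I)$ lies inside $W^u_{\rm loc}(x)$ and contains $\Lambda\cap W^u_{\rm loc}(x)$ in its interior.

For $y\in\Lambda\cap W^{ss}_{\rm loc}(x)$ near $x$, the leaf $W^u_{\rm loc}(y)$ is the graph of a function $v_y$ over $\mathcal I$. Put $\zeta=\sup_{\mathcal I}|v_y|$. Then $|y-x|\le C\zeta$, and $\zeta\to0$ as $y\to x$. We claim that, for a suitable block, there is $d_1$ such that
$$v_y=\Pi_y+O(\zeta^{3/2})\quad\text{on }\mathcal I, \tag{3.15}$$
where $\Pi_y$ is an $\mathbb R^2$-valued polynomial of degree less than $d_1$.

Choose a small constant $\eta>0$ and an integer $k\ge4/(\eta\chi_u)$. The $C^k$ norms of local unstable manifolds grow subexponentially along typical orbits. Take a block on which this is uniform. For small $\zeta$ there is $m\in[\eta|\log\zeta|,2\eta|\log\zeta|]$ such that $f^{-m}x$ belongs to a fixed set on which the tubular coordinates have bounded $C^k$ norms near the origin. If $\eta$ is small in terms of $f$, then in these coordinates $f^{\pm m}$ has $C^2$ norm $O(\zeta^{-1/10})$.

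The preimage under $f^m$ of the graph of $v_y$ is a graph of height $O(\zeta^{9/10})$. Its domain has length $e^{-m\chi_u+o(m)}$, and its $C^k$ norm is $e^{o(m)}$. It therefore differs by $O(\zeta^2)$ from its Taylor polynomial of degree less than $k$.

Now apply $f^m$ and linearize along the $t$-axis. Products of the matrices (3.13) still have degree at most $d_0$. So the graph of $v_y$ has a parametrization
$$t\mapsto\big(t+O(\zeta^{4/5}),\ \Pi_y(t)+O(\zeta^{17/10})\big),$$
where $\deg\Pi_y<k+d_0$ and $\Pi_y=O(\zeta^{4/5})$. Then also $\Pi_y'=O(\zeta^{4/5})$, and (3.15) follows.

#### 3.5.3. The slope is polynomial

Take $q=2d_1$, write $x^i=\varphi_x(t_i)$, and let $y$ be as in (3.12). By transversality, $|[x^i,y]-x^i|\le C\zeta$. So (3.12) and (3.15) show that $\Pi_y(t_i)$ lies within $O(\zeta^{3/2})$ of the line spanned by $(T_x(t_i),1)$. A limit point of $\Pi_y/\zeta$ is therefore a nonzero pair of polynomials $(\Pi_1,\Pi_2)$ with
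$$\Pi_1(t_i)=T_x(t_i)\,\Pi_2(t_i)\qquad(i=1,\dots,q).$$

Thus the $q$ vectors $(t_i^l,\,T_x(t_i)t_i^l)_{0\le l<d_1}\in\mathbb R^q$ are almost surely linearly dependent. They are independent and identically distributed, so their law is carried by a hyperplane. Since $h>0$, the measure $\mu_x^u$ has no atoms. Hence $T_x$ agrees with one rational function $S_x$ almost everywhere on $\Lambda\cap W^u_{\rm loc}(x)$.

By the density theorem, $T_x=S_x$ on a set of $\mu_x^u$-density one at $t=0$. By (3.14) and ergodicity, this holds for a.e. $x\in M$, and the uniquely determined functions $S_x$ satisfy (3.14). Consider backward returns to a set on which the convergence to density one is uniform. They show that $T_x=S_x$ almost everywhere on the whole leaf.

The complex poles of $S_{fx}$ are those of $S_x$ multiplied by $\rho_x$. By recurrence, the only possible pole is $t=0$. It does not occur, because $E^{ss}$ is continuous on $\Lambda$. So $S_x$ is a polynomial, of uniformly bounded degree. This proves (2).

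For an attractor with a dominated splitting into three lines, the limits in Lemma 3.5 are uniform if $d_0$ is large enough. Then $T_x(t)$ is defined everywhere and, up to choices of orientation, is continuous in $(x,t)$. The SRB measure has full support, and its unstable conditional measures are equivalent to length. So $T_x$ is a polynomial of bounded degree for a dense set of $x$, and hence for all $x$. ∎

### 3.6. Proof of Theorem 2.3

Let $f$ be $C^1$-close to the automorphism $A$, and suppose that $\dim\mu\ne D_L(\mu)$. Passing to inverses if necessary, we may assume that $\dim E^u=1$. As in Section 3.5, we have $\delta^{ss}>0$ and $\gamma<1$, and (3.12) holds.

Let $\lambda,\lambda'$ be the contracting eigenvalues of $A$, with $|\lambda'|\le|\lambda|$. The expansion rate $|\lambda\lambda'|^{-1}$ exceeds $|\lambda/\lambda'|$. Hence the unstable holonomies of $f$ between stable leaves are $C^1$ [23]. By (3.12), their derivatives map $E^{ss}(x)$ to $E^{ss}(x')$ for almost all pairs $x,x'$ on a local unstable leaf in a block. By invariance and recurrence, the same holds for almost all pairs on a common unstable leaf. Recall also that $\mu$ has full support and local product structure.

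#### 3.6.1. Non-real eigenvalues

Here $Df|E^s$ is nearly conformal, so it also has continuous linear holonomies along stable leaves. These preserve forward exponents, and hence preserve $E^{ss}$. By local product structure, $E^{ss}$ agrees almost everywhere with a continuous invariant line field; see [2]. This is impossible at a fixed point of $f$, where the stable eigenvalues are not real.

#### 3.6.2. Real eigenvalues

The characteristic polynomial of $A$ is irreducible, so $|\lambda'|<|\lambda|$. Thus $f$ is partially hyperbolic and $E^{ss}$ is continuous. It is then preserved by all unstable holonomies, so $E^u$ and $E^{ss}$ are jointly integrable.

Gan and Shi [10] proved that for a jointly integrable, partially hyperbolic $C^2$ Anosov diffeomorphism of $\mathbb T^3$, the conjugacy with $A$ preserves the strong foliation, and the middle exponent of every periodic orbit is that of $A$. In particular $\chi=-\log|\lambda|$, and the conjugacy preserves $h$ and $h^{ss}$. By (2.1), we may now assume that $f=A$, still with $\delta^{ss}>0$ and $\gamma<1$.

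We finish with Hochman's separation argument [12]. Let $\xi$ be the partition into stable plaques of a fine Markov partition. Lift each rectangle to $\mathbb R^3$, and denote the lift of $z$ by $\tilde z$. Let $\pi\ne0$ be a linear functional with coefficients in $\mathbb Q(\lambda)$ such that $\pi A=\lambda\pi$, and put $a(z)=\pi(\tilde z)$.

On each plaque, $a$ is an affine function of $b$, with slope bounded away from $0$ and $\infty$. The past symbols determine $a$ at an exponential rate. As in Lemma 3.4, it follows that $I([a]_N;\xi)=o(N)$. By (3.4), both $H([a]_N)$ and $H([a]_N\mid\xi)$ equal $\gamma N+o(N)$.

Write $\tilde z=A^n\widetilde{A^{-n}z}+e_n$. The vector $e_n\in\mathbb Z^3$ is constant on the atoms of $\xi_n$, and $|e_n|\le C\|A\|^n$. We have
$$a=X+Y,\qquad X=\lambda^na\circ A^{-n},\qquad Y=\pi(e_n).$$
Put $j=\lceil-n\log_2|\lambda|\rceil+j_0$, with a constant $j_0$ so large that $\mathcal B_j$ refines $\xi_n$. Taking norms in the cubic field gives $|\pi(e)|\ge C^{-1}|e|^{-2}$ for $e\in\mathbb Z^3\setminus\{0\}$. So there is an integer $K$ such that, with $j'=j+Kn$, the variable $[Y]_{j'}$ determines $e_n$.

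Apply Proposition 3.1 with $\mathcal G=\sigma(\xi,[X]_j,[Y]_j)$. By invariance of $\mu$ and the entropy formulas for $a$, both $H([X]_{j'}\mid\mathcal G)$ and $H([a]_{j'}\mid\mathcal G)$ are at most $\gamma Kn+o(n)$. Since $Y$ is $\mathcal B_k$-measurable for $k\ge j$, Lemma 3.2 and (3.1) give
$$R_l\le C(r_l+1/l)n+o(n).$$
Let $n\to\infty$, then $l\to\infty$, then $m\to\infty$, and finally $\beta\to0$. We obtain $H(e_n\mid\mathcal G)=o(n)$.

Given $a$, the pair $([X]_j,[Y]_j)$ takes boundedly many values. Hence $H(e_n\mid\xi,a)=o(n)$. But $\xi$, $a$ and $e_n$ determine $z$ to within $C|\lambda'|^n$. Therefore $\delta^{ss}=0$, a contradiction. ∎

### 3.7. Proof of Proposition 3.1

We may assume that $\beta\le(1-\gamma)/2$. It suffices to prove the inequality with $5\beta$ in place of $\beta$.

We use Hochman's inverse theorem [12, Theorem 2.7]. It provides $\delta=\delta(\beta,m)>0$ such that the following holds for all large $K$. If $X,Y\in[0,1)$ are independent and
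$$H([X+Y]_K)<H([X]_K)+\delta K,$$
then there are disjoint sets $S_1,S_2\subset\{1,\dots,K\}$ with $|S_1\cup S_2|>(1-\beta)K$ and
$$
\begin{aligned}
P\big(\mathbf H([X]_{k+m}\mid[X]_k)>(1-\beta)m\big)&>1-\beta&&(k\in S_1),\\
P\big(\mathbf H([Y]_{k+m}\mid[Y]_k)<\beta m\big)&>1-\beta&&(k\in S_2).
\end{aligned}
$$

#### 3.7.1. One short window

Put
$$\Sigma=\frac4{1-\gamma}\sum_{k=1}^{K-m}\mathbb E\Big(\frac1m\mathbf H([X]_{k+m}\mid[X]_k)-\gamma\Big)_+ .$$
In the situation just described, $|S_1|\le\Sigma+m$. Hence
$$H([Y]_K)\le m+\frac1m\sum_{k=1}^KH([Y]_{k+m}\mid[Y]_k)\le3\beta K+2m+\Sigma .$$
If instead the entropy grows by at least $\delta K$, we use $H([Y]_K)\le K$. So for all independent $X,Y\in[0,1)$,
$$H([Y]_K)\le3\beta K+2m+\Sigma+\delta^{-1}\big(H([X]_K+[Y]_K)-H([X]_K)+1\big).$$

Both sides are continuous functions of the joint law of $([X]_K,[Y]_K)$. This law ranges over a compact simplex, in which the product laws are the zeros of $I([X]_K;[Y]_K)$. So the inequality holds without independence if we add $1+C_1I([X]_K;[Y]_K)$ on the right, for a suitable $C_1$.

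Fix $K$ large, with $\beta K\ge2m+1+2/\delta$. Then, for arbitrary $X,Y\in[0,1)$,
$$H([Y]_K)\le4\beta K+\Sigma+\delta^{-1}\big(H([X+Y]_K)-H([X]_K)\big)+C_1I([X]_K;[Y]_K). \tag{3.16}$$

#### 3.7.2. Summation

Now let $X,Y$ be as in the proposition. All quantities below are conditional on $\mathcal G$, which we omit from the notation. Write $Q=Q_l$ and $h_0=H([X]_{j'}\mid[Y]_{j'})$. By the chain rule and (3.1),
$$h_0+l\ge\frac1l\sum_{k=j}^{j'-1}H([X]_{k+l}\mid[X]_k,[Y]_{j'})\ge\gamma L-R_l .$$
Also $H([X]_{j'})\ge h_0$ and $H([X+Y]_{j'})\ge h_0-1$. It follows that
$$0\le I([X]_{j'};[Y]_{j'})\le Q,\qquad H([X+Y]_{j'})-h_0\le Q,\qquad H([X]_{j'})-\gamma L\le Q. \tag{3.17}$$

For $i=j,j+K,\dots$ with $i+K\le j'$, apply (3.16) to the fractional parts of $2^iX$ and $2^iY$, conditionally on $([X]_i,[Y]_i)$. Take expectations and sum over $i$. We estimate the four resulting sums by the chain rule and (3.17).

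- The left-hand sides add up to at least
$$\sum_iH([Y]_{i+K}\mid[Y]_i,[X]_{j'})\ge H([Y]_{j'})-Q-K.$$
- The mutual informations add up to at most
$$\sum_iI([X]_{i+K};[Y]_{j'}\mid[X]_i)\le Q.$$
- The entropy differences add up to at most
$$H([X+Y]_{j'})+L/K-(h_0-K)\le Q+K+L/K.$$
- By (3.1), the expectation in $\Sigma$ that belongs to the scale $k$ is at most
$$\frac1m\Big(H([X]_{k+m}\mid[X]_k)-\gamma m+\Gamma([X]_{k+m},\gamma m\mid[X]_k,[Y]_{j'})\Big).$$
This is nonnegative for every $k\in[j,j')$, and its sum over these $k$ is at most $Q+m+R_m$.

Since $1/(\delta K)\le\beta$, these estimates give
$$H([Y]_{j'})\le5\beta L+\frac{4R_m}{1-\gamma}+C_0(Q+1),$$
where $C_0$ depends only on $\gamma$, $\beta$ and $m$. ∎
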